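# Hyperbolic Volume in Scalar Curvature Geometry

Claude

*Autonomous unpublished manuscript*

**Contents.** 1 Introduction · 2 Heredity with Volume · 3 Hierarchies of Walls · References

## 1 Introduction

We prove Schoen's volume conjecture in dimension four: on a closed hyperbolic 4-manifold, the hyperbolic metric has the least volume among all metrics with $scal\ge-12$. For this we turn the dimensional descent along minimal hypersurfaces, usually a source of obstructions, into a sharp inequality for volumes.

We first review the problem, then state the results and sketch the proofs.

### 1.1 Obstructions and Sharp Bounds

**A. Heredity of $scal>0$.** Schoen and Yau [SY] found that a stable minimal hypersurface inherits a lower scalar curvature bound from its ambient space. Iterating this gives obstructions to $scal>0$. Lohkamp [Lo] proposed to carry the iteration through the singularities which occur above dimension 7.

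The qualitative aims of this programme have now largely been reached. The positive mass theorem [BW], the Riemannian Penrose inequality [BZ1] and the enlargeability obstruction [BZ2] hold in all dimensions. Recent preprints also show that $scal>0$ forces rational inessentiality [O1] and the vanishing of higher $\hat A$-genera [MW].

**B. Schoen's Conjecture.** The quantitative theory is far less complete. Let $(M^n,g_0)$ be closed and hyperbolic. Schoen [S] conjectured that
$$scal_g\ge-n(n-1)\quad\Longrightarrow\quad vol(M,g)\ge vol(M,g_0).$$

- For $n=2$ this is the Gauss–Bonnet theorem. For $n=3$ it follows from Perelman's Ricci flow with surgery [P], cf. [AST].
- For $n\ge4$, Besson, Courtois and Gallot proved it for metrics close to $g_0$ [BCG1], and under the stronger hypothesis $Ric_g\ge-(n-1)g$ [BCG2].
- LeBrun [Le] proved the analogue for complex hyperbolic surfaces. His Seiberg–Witten argument has no known counterpart for real hyperbolic manifolds.
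- The closest general result is the preprint [O2]. It bounds $\int(scal^-)^{n/2}$ below by a dimensional multiple of the simplicial volume. This gives the conjecture up to a constant factor.

To our knowledge, the sharp inequality was not known for any closed hyperbolic manifold of dimension at least four.

**C. Heredity with Volume.** In the classical descent, the weight on a hypersurface matters only up to a constant multiple, and so it carries no information on volume. We use monotone families of hypersurfaces and take their normal speeds as weights. These speeds compute the volume, and we arrange that their size also enters the curvature inequality.

### 1.2 Statement of Results

We write $scal^-=\max(-scal,0)$.

**Theorem 1 (Schoen's Conjecture in Dimension Four).** *Let $(M^n,g_0)$ be a closed hyperbolic manifold with $n=4$ or $n=3$. Every Riemannian metric $g$ on $M$ satisfies*
$$\int_M(scal_g^-)^{n/2}\,dV_g\ \ge\ \big(n(n-1)\big)^{n/2}\,vol(M,g_0).$$
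*In particular, $scal_g\ge-n(n-1)$ implies $vol(M,g)\ge vol(M,g_0)$.*

The case $n=3$ is not new, but the present proof does not use the Ricci flow.

**Theorem 2 (Yamabe Invariant and Rigidity).** *Equality holds in Theorem 1 only if $g$ is isometric to a multiple of $g_0$. The Yamabe invariant of a closed hyperbolic 4-manifold is*
$$\sigma(M)=-12\,vol(M,g_0)^{1/2}=-8\pi\sqrt{3\chi(M)}.$$

The local part of the argument works up to dimension seven.

**Theorem 3 (Volume Comparison for Polytopes).** *Let $\Pi\subset\mathbb H^n$, $2\le n\le7$, be a compact simple convex polytope. Let $g$ be a smooth metric on $\Pi$ whose facets have nonnegative mean curvature and whose dihedral angles are nowhere larger than the hyperbolic ones. Then*
$$\int_\Pi(scal_g^-)^{n/2}\,dV_g\ \ge\ \big(n(n-1)\big)^{n/2}\,vol_{\mathbb H^n}(\Pi).$$

In particular, the inequality of Theorem 1 holds for compact hyperbolic reflection orbifolds of dimension at most seven.

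**Remark.** We do not prove the conjecture for closed manifolds of dimension $n\ge5$. Our passage from polytopes to closed manifolds uses a compact right-angled polytope, and these exist only for $n\le4$, cf. [PV].

### 1.3 Outline of the Strategy

**A. Lapses.** We sweep a convex body in $\mathbb H^n$ by hyperplanes, and imitate this in the given manifold by a monotone family of $\mu$-bubbles. Their normal speed, the *lapse*, becomes a weight on each slice. The mean curvature of later slices is prescribed in terms of the reciprocals of the earlier lapses.

After $n$ steps we reach a point. There the inherited inequality reads
$$scal^-\ge\sum_{j\ne k}\lambda_j\lambda_k,$$
up to an arbitrarily small error. Here $\lambda_j$ is the ratio of the hyperbolic lapse to the actual one. The inequality of arithmetic and geometric means now compares the volume elements.

**B. Labels.** We replace each facet of a polytope by a function $p_i\ge0$ which becomes large there. It is labelled by the normal vector of the corresponding hyperbolic facet. A slice may meet a facet which its hyperbolic model misses. To handle this, we move the labels inward until they touch the model slice.

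**C. Walls.** We place a right-angled tiling of $\mathbb H^n=\widetilde M$ in an arbitrary position. One type of mirror at a time, we replace its mirrors by stationary hypersurfaces for $g$. This assigns disjoint regions to the chambers, and part A applies to each region. Averaging over all positions of the tiling gives Theorem 1.

**D. Earlier Ideas.** Weighted descent goes back to [SY], and $\mu$-bubbles to Gromov, cf. [G2]. The comparison of polytopes under scalar curvature bounds is due to Gromov [G1]. Li [Li] approached it with capillary surfaces, and Brendle [Br] by smoothing the boundary. The construction in Ch. 2.2 is a variant of Moreau's catching-up algorithm [Mo]. Lemma 3.3 is a trapping statement of the kind proved in [BL]. The final average resembles the smearing of Gromov and Thurston [T]. We use no result of the recent preprints cited above.

**E. Organization.** Ch. 2 proves the sharp heredity inequality and Theorem 3. Ch. 3 constructs the walls and proves Theorems 1 and 2.

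### 1.4 Setup and Notations

We write $\langle\cdot,\cdot\rangle$ for the Lorentz product on $\mathbb R^{m,1}$, and $\mathbb H^m$ for the future sheet of $\langle y,y\rangle=-1$. A vector $a$ **touches** a set $K\subset\mathbb H^m$ if $\langle a,\cdot\rangle\le0$ on $K$, with equality somewhere. Such a vector is spacelike or zero, and we put $|a|=\langle a,a\rangle^{1/2}$.

For a weight $e^{-f}$, put $\Delta_f=\Delta-\nabla f\cdot\nabla$. For a hypersurface with outer normal $\nu$, put $H_f=\operatorname{div}\nu-\nu(f)$. Given a smooth function $h$, let
$$\mathcal F_h(E)=\int_{\partial^*E}e^{-f}-\int_Ehe^{-f}.$$
We use the following standard facts in ambient dimension $m\le7$, cf. [Ma].

**(M1)** The interior boundary of a local minimizer is smooth and embedded, with $H_f=h$. Uniform bounds on the metric, $f$, $h$ and their derivatives give uniform bounds on this boundary and a uniform tubular radius. Sequences of such minimizers subconverge to minimizers, smoothly and with multiplicity one.

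**(M2)** If $h\le h^*$, then $\mathcal F_h(E\cap E^*)+\mathcal F_{h^*}(E\cup E^*)\le\mathcal F_h(E)+\mathcal F_{h^*}(E^*)$. Hence there are smallest and largest minimizers, and they increase with $h$.

**(M3)** Suppose $h\le0$ on a small ball $B_r$, and a minimizer $E$ has positive volume in $B_{r/2}$. Then $vol(E\cap B_r)\ge cr^m$, with $c$ independent of $h$. The proof uses only competitors contained in $E$. The same holds for the complement of $E$ when $h\ge0$.

## 2 Heredity with Volume

Throughout this chapter, $2\le n\le7$ is fixed.

### 2.1 Systems

**Definition 2.1 (Systems).** *A system of dimension $m$, $0\le m\le n$, consists of the following data.*

- *A compact convex set $K\subset\mathbb H^m$ with nonempty interior, finitely many **labels** $a_i\in\mathbb R^{m,1}$ touching $K$, and $n-m$ future timelike vectors $o_j$.*
- *A compact Riemannian $m$-manifold $X$ with boundary, smooth functions $f$, $p_i\ge0$ and $\varphi_j>0$ on $X$, and a continuous function $V\ge0$.*

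*Put*
$$P=\sum p_ia_i,\qquad O=\sum\frac{o_j}{\varphi_j},\qquad Y=P+O,$$
$$S=scal+2\Delta f-|\nabla f|^2-\sum|\nabla\log\varphi_j|^2 .$$
*We require that the **excess***
$$\mathcal D=S+V-2\sum|a_i||\nabla p_i|+\langle Y,Y\rangle-\sum\frac{\langle o_j,o_j\rangle}{\varphi_j^2}\tag{1}$$
*is nonnegative on $X$.*

To control the slices near $\partial X$, we need the freedom to make the $p_i$ very large there.

**Definition 2.2 (Sealed and Essential Systems).** *For $m\ge1$, a **sealed system** is a family of systems, indexed by $\Lambda\ge1$, which differ only in their functions $p=p^\Lambda$. We require a collar $U$ of $\partial X$ and smooth functions $\hat p_i\ge0$ on $U$ such that*

- *$\hat P=\sum\hat p_ia_i$ is spacelike on $U$,*
- *$p^\Lambda-\Lambda\hat p$ is bounded in $C^1(U)$, uniformly in $\Lambda$.*

*Orthogonal projection to any tangent space $T_y\mathbb H^m$ identifies the set of spacelike vectors with $S^{m-1}$ up to homotopy. The sealed system is **essential** if $\hat P|_{\partial X}$ has odd degree. For $m=1$, the degree is the number of preimages of a point of $S^0$, modulo 2.*

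*A system of dimension $0$ is essential if $X$ has an odd number of points.*

**Lemma 2.3 (Sealing).** *Suppose that, on the $w$-neighborhood of $\partial X$, a system satisfies*
$$\mathcal D\ge c\Lambda^2,\qquad\langle P,P\rangle\ge c\Lambda^2,\qquad\sum|a_i|\,(p_i+|\nabla p_i|)+|\langle P,O\rangle|\le C\Lambda .$$
*If $\Lambda\ge\Lambda_0(c,C,w)$, it belongs to a sealed system with $\hat p=p$.*

**Proof.** Let $\chi\ge1$ be smooth and equal to $1$ outside this neighborhood. Replacing $p$ by $\chi p$ gives, in the neighborhood, an excess of at least
$$c\chi^2\Lambda^2-2C(\chi+|\nabla\chi|)\Lambda .$$
For large $\Lambda$, this is nonnegative if $|\nabla\chi|\le c\Lambda\chi^2/4C$. Since $\int_1^\infty\chi^{-2}d\chi=1$, this constraint allows $\chi$ to rise from $1$ to any prescribed value within a distance $O(1/\Lambda)$. So $\chi$ can be made equal to any constant $\ge1$ on the $w/2$-neighborhood. □

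The main result of this chapter is the following inequality.

**Proposition 2.4 (Sharp Heredity).** *Every essential system satisfies*
$$\int_XV^{n/2}\prod_j\varphi_j\ \ge\ \big(n(n-1)\big)^{n/2}\int_K\prod_j|\langle o_j,y\rangle|\,dy.\tag{2}$$

### 2.2 Transport of Labels

Let $m\ge1$, and let $\gamma$ be a unit speed geodesic with $\gamma(J)\subset\operatorname{int}K$, where $J=[s_1,s_2]$. Put
$$o(s)=\gamma(s),\qquad e(s)=\gamma'(s),\qquad K_s=K\cap e(s)^\perp .$$
Then $e'=o$, and the hyperplanes $e(s)^\perp$ foliate $\mathbb H^m$.

**Lemma 2.5 (Transport).** *There are Lipschitz paths $a_i(s)$, $s\in J$, with the following properties.*

1. *$a_i(s)$ touches $K_s$, and $|a_i(s)|=|a_i|$.*
2. *$\langle a_i(s),a_k(s)\rangle\ge\langle a_i,a_k\rangle$, and $a_i-a_i(s)$ lies in the closed future cone.*
3. *$\langle a_i'(s),e(s)\rangle=0$ for almost every $s$.*

**Proof.** Put $K_s^\pm=K\cap\{\pm\langle e(s),\cdot\rangle\ge0\}$. Zero labels are left unchanged. By scaling, consider a label $a$ with $|a|=1$. Choose $s_0$ such that $\langle a,\cdot\rangle$ vanishes at a point of $K_{s_0}$.

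For $s_0\le s\le s_2$, we construct a Lipschitz path with $a(s_0)=a$ such that $a(s)$ touches $K_s^+$ and
$$-a'(s)\in\operatorname{cone}\big(K_s\cap a(s)^\perp\big)\quad\text{for a.e. }s.\tag{3}$$
Here cone denotes the convex cone spanned by a set, and the cone of the empty set is $\{0\}$.

The set $K$ contains points beyond $\gamma(s_2)$. By convexity, every point of $K_s^+$ therefore lies within $C\Delta$ of $K^+_{s+\Delta}$, for small $\Delta>0$. Suppose that a unit vector $b$ touches $K_s^+$ at $y$. Replace it by $b\cosh t-y\sinh t$, with the least $t\ge0$ for which this vector touches $K^+_{s+\Delta}$. Then
$$t\le\operatorname{dist}(y,K^+_{s+\Delta})\le C\Delta .$$
The increment is $-ty+O(t^2)$. It vanishes unless $y$ lies between the hyperplanes with parameters $s$ and $s+\Delta$.

Repeat this step and let $\Delta\to0$. The resulting polygonal paths are uniformly Lipschitz, so a subsequence converges. The limit touches $K_s^+$. Its increments over $[s,s+t]$ are limits of nonpositive combinations of points of $K$ within $O(t)$ of both $e(s)^\perp$ and $a(s)^\perp$. This proves (3).

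The parameters for which $a(s)$ touches $K_s$ form a closed set containing $s_0$. Suppose there is a complementary interval, with left endpoint $s'$. By (3), $a(s)=a(s')$ on it. Thus $\langle a(s),\cdot\rangle$ vanishes at a point of $K_{s'}$ and at a point of $K_s^+$. By convexity it vanishes at a point of $K_s$, a contradiction.

For $s_1\le s\le s_0$, we run the same construction backward with $K_s^-$. Now 1, 3 and the second half of 2 follow from (3).

It remains to compare two labels. If both move forward, extend each path by a constant before its starting time. At time $s$, both are nonpositive on $K_s^+$, so their product is nondecreasing by (3). The backward case is the same.

Suppose finally that $a_i$ moves forward to $s$ and $a_k$ moves backward to $s$. First move $a_i$. Its increments are nonpositive combinations of points of $K$, where $\langle a_k,\cdot\rangle\le0$. Then move $a_k$. Its increments are nonpositive combinations of points of $K_s^+$, where $\langle a_i(s),\cdot\rangle\le0$. Neither move decreases the product. □

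### 2.3 Descent to a Slice

**Proof of 2.4.** We use induction on $m$.

For $m=0$, we have $K=\{y\}$. All labels vanish, and $o_j=c_jy$ with $c_j>0$. Put $\lambda_j=c_j/\varphi_j$. At any point of the nonempty set $X$, the inequality $\mathcal D\ge0$ reads
$$V\ \ge\ \sum_{j\ne k}\lambda_j\lambda_k\ \ge\ n(n-1)\Big(\prod_j\lambda_j\Big)^{2/n}.$$
This gives (2).

Now let $m\ge1$. Fix $\gamma$ as in Ch. 2.2, and take $p=p^\Lambda$. The large number $\Lambda$ will be chosen in Step 4, independently of $s\in J$.

**Step 1: A monotone family.** Define $P_s$, $\hat P_s$ and $Y_s=P_s+O$ using the labels $a_i(s)$. By 2.5, $\langle Y_s,Y_s\rangle\ge\langle Y,Y\rangle$. So the excess $\mathcal D_s$ formed with these labels satisfies $\mathcal D_s\ge\mathcal D$. Put
$$h_s=-\langle Y_s,e(s)\rangle .$$
For almost every $s$, property 3 of 2.5 gives
$$\partial_sh_s=-\langle Y_s,o(s)\rangle\ge0.\tag{4}$$
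The inequality holds because $o(s)\in K_s$ and the $o_j$ are future timelike. It is strict if $m<n$.

Let $E_s$ be the largest minimizer of $\mathcal F_{h_s}$ among all sets of finite perimeter in $X$. Only perimeter in the interior of $X$ is counted. By (M2), the $E_s$ increase with $s$. Hence
$$\mathbf m(s)=\int_{E_s}V^{n/2}\prod\varphi_j$$
is nondecreasing. Fix an interior $s\in J$ at which $\mathbf m$, $vol(E_s)$ and the labels are differentiable, and (4) holds. Almost every $s$ qualifies. Write $e=e(s)$, $o=o(s)$, $h=h_s$ and $\Sigma=\partial E_s\cap\operatorname{int}X$.

**Step 2: The lapse.** As $t\downarrow0$, the sets $E_{s+t}$ decrease to a minimizer of $\mathcal F_h$ containing $E_s$, hence to $E_s$. Over compact parts of $\Sigma$, the boundary $\partial E_{s+t}$ is therefore the normal graph of a function $u_t\ge0$, and $u_t\to0$ smoothly.

Subtract the equations of the two boundaries. Then $u_t/t$ solves a linear elliptic equation whose coefficients and right side converge smoothly to those of
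$$\mathcal L\varphi:=-\Delta_f\varphi-\Big(|II|^2+(Ric+\nabla^2f)(\nu,\nu)+\nu(h)\Big)\varphi=-\langle Y_s,o\rangle.\tag{5}$$
Since $vol(E_s)$ is differentiable at $s$, the functions $u_t/t$ are locally bounded in $L^1$. By elliptic estimates, a subsequence converges locally smoothly to a solution $\varphi\ge0$ of (5). Fatou's lemma gives
$$\int_\Sigma V^{n/2}\,\varphi\prod\varphi_j\ \le\ \mathbf m'(s).\tag{6}$$
By the strong maximum principle, $\varphi$ is positive or identically zero on each component of $\Sigma$. It is positive on every component on which the right side of (5) is somewhere positive.

**Step 3: The excess is inherited.** Write $v^\perp=v-\langle v,e\rangle e$. Where $\varphi>0$, we equip $\Sigma$ with these data:

- the convex set $K_s$, the labels $a_i(s)^\perp$, and the timelike vectors $o_j^\perp$ and $o$;
- the function $f-\log\varphi$, the lapses $\varphi_j$ and $\varphi$, and the restrictions of the $p_i$ and of $V$.

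The new labels touch $K_s$, and the new vector $Y$ is $Y_s^\perp+o/\varphi$.

The Gauss equation and $H_f=h$ give
$$scal_\Sigma+2\Delta_\Sigma f-|\nabla^\Sigma f|^2=scal+2\Delta f-|\nabla f|^2-2(Ric+\nabla^2f)(\nu,\nu)+h^2-|II|^2 .$$
Adding the new lapse changes $S$ by $-2\Delta_f\varphi/\varphi$. Thus
$$S_\Sigma=S+\sum(\nu\log\varphi_j)^2+|II|^2+h^2+2\nu(h)+2\,\mathcal L\varphi/\varphi .$$
We have
$$\nu(h)=-\sum\langle a_i(s),e\rangle\,\nu(p_i)+\sum\frac{\langle o_j,e\rangle}{\varphi_j}\,\nu\log\varphi_j,$$
and, by (5),
$$\Big\langle Y_s^\perp+\frac o\varphi,\,Y_s^\perp+\frac o\varphi\Big\rangle-\frac{\langle o,o\rangle}{\varphi^2}=\langle Y_s,Y_s\rangle-h^2-2\,\frac{\mathcal L\varphi}\varphi .$$
Inserting these identities into (1), we find
$$\begin{aligned}\mathcal D_\Sigma-\mathcal D_s={}&|II|^2+\sum_j\Big(\nu\log\varphi_j+\frac{\langle o_j,e\rangle}{\varphi_j}\Big)^2\\&+2\sum_i\Big(|a_i(s)||\nabla p_i|-|a_i(s)^\perp||\nabla^\Sigma p_i|-\langle a_i(s),e\rangle\,\nu(p_i)\Big).\end{aligned}$$
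The last sum is nonnegative by Cauchy–Schwarz, since $|a_i(s)|^2=|a_i(s)^\perp|^2+\langle a_i(s),e\rangle^2$. Hence
$$\mathcal D_\Sigma\ge\mathcal D_s\ge0.\tag{7}$$

**Step 4: The collar.** Let $d$ be the distance to $\partial X$. Choose $w$ such that $\{d\le5w\}$ is a collar contained in $U$. The constants in this step are independent of $\Lambda$ and $s$.

On $U$ we have $\langle\hat P_s,\hat P_s\rangle\ge\langle\hat P,\hat P\rangle\ge4\eta^2$ for some $\eta>0$. For large $\Lambda$, it follows that
$$\mathcal D_s\ge c\Lambda^2,\qquad h=-\Lambda\langle\hat P_s,e\rangle+O(1),\qquad|\nabla h|\le C\Lambda\quad\text{on }U.$$

We claim that, for large $\Lambda$ and within $\{w\le d\le4w\}$,
$$\{\langle\hat P_s,e\rangle\le-\eta\}\subset\operatorname{int}E_s,\qquad\{\langle\hat P_s,e\rangle\ge\eta\}\cap\overline{E_s}=\emptyset.\tag{8}$$
Indeed, about a point of the first set there is a ball $B_r$ of fixed radius on which $h\ge\eta\Lambda/2$. Comparison with $E_s\cup B_r$ gives $vol(B_r\setminus E_s)\le C/\Lambda$. By (M3), $B_{r/2}\subset E_s$. The second assertion is symmetric.

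Consequently,
$$\langle P_s^\perp,P_s^\perp\rangle\ge c\Lambda^2\quad\text{on }\Sigma\cap\{w\le d\le4w\}.\tag{9}$$
Choose a regular value $d_0\in[2w,5w/2]$ of $d|_\Sigma$. Let $X_1$ be $\Sigma\cap\{d\ge d_0\}$, with the components on which $\varphi=0$ removed.

If $m=1$, then $P_s^\perp=0$, so $\Sigma$ misses $\{w\le d\le4w\}$. No point is removed, since (4) is strict.

Suppose $m\ge2$. The function $\langle P_s^\perp,\cdot\rangle$ is nonpositive on $K_s$, which contains a ball of fixed radius about $o$. With (9), this gives $-\langle Y_s,o\rangle\ge c\Lambda$ on $\Sigma\cap\{w\le d\le4w\}$. So only closed components are removed. By (5),
$$(-\Delta_f+C\Lambda)\varphi\ge c\Lambda\quad\text{on }\Sigma\cap\{w\le d\le4w\}.$$

Let $\zeta$ be a fixed cut-off function on $X$, supported in $\{w<d<4w\}$ and equal to $1$ on $\{2w\le d\le3w\}$. Since $|H_f|\le C\Lambda$, its restriction to $\Sigma$ satisfies $|\Delta_f\zeta|\le C\Lambda$. The maximum principle gives $\varphi\ge c'\zeta$.

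The new vector $O^\perp+o/\varphi$ is therefore bounded on the $w/2$-neighborhood of $\partial X_1$. By (7) and (9), Lemma 2.3 applies once $\Lambda$ is large. Thus $X_1$ is sealed.

**Step 5: The degree.** The difference $\hat P-\hat P_s$ is causal or zero, so the Lorentz square is concave along the segment from $\hat P$ to $\hat P_s$. This segment stays spacelike. Hence $\hat P_s$ has odd degree on $B=\{d=d_0\}$.

Let $Z$ be the projection of $\hat P_s$ to $T_o\mathbb H^m$, and let $Z'$ be the component of $Z$ orthogonal to $e$. We have $|Z|\ge2\eta$. By (8), the zeros of $Z'$ in $B\cap E_s$ are exactly the points of $B$ at which $Z$ is a negative multiple of $e$. After a small perturbation, their number is odd.

For $m\ge2$, this says that $Z'$ has odd degree on $\partial(B\cap E_s)=\partial X_1$. For large $\Lambda$, the same is then true of $P_s^\perp$.

For $m=1$, it says that $B\cap E_s$ has an odd number of points. The compact 1-manifold $\overline{E_s}\cap\{d\ge d_0\}$ has an even number of boundary points. So $X_1$ has an odd number of points.

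In both cases $X_1$ is essential.

**Step 6: Integration.** By (6) and the induction hypothesis,
$$\mathbf m'(s)\ge\big(n(n-1)\big)^{n/2}\int_{K_s}|\langle o(s),y\rangle|\prod|\langle o_j,y\rangle|\,dy\quad\text{for a.e. }s\in J.$$
The factor $|\langle o(s),y\rangle|$ is the normal speed of the hyperplanes $e(s)^\perp$. Integrating over $J$ proves (2), with $K$ replaced by its part between $e(s_1)^\perp$ and $e(s_2)^\perp$.

The hyperplanes perpendicular to a diameter of $K$ at its endpoints support $K$. Letting $\gamma(J)$ approach a diameter from the interior proves (2). □

### 2.4 Polytopes

**Proof of Theorem 3.** Let $F_i$ be the facets of $\Pi$. Let $a_i^0$ be their hyperbolic outer unit normals, and $\nu_i$ their outer unit normals for $g$. The hypothesis on angles says that $g(\nu_i,\nu_k)\le\langle a_i^0,a_k^0\rangle$ on $F_i\cap F_k$.

Choose $y_i$ in the relative interior of $F_i$. For small $t>0$, put $a_i=a_i^0\cosh t-y_i\sinh t$. These vectors bound a polytope $K$, which tends to $\Pi$ as $t\to0$. Differentiating at $t=0$ shows that
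$$\langle a_i,a_k\rangle>\langle a_i^0,a_k^0\rangle\quad\text{for }i\ne k.$$

Choose a smooth function $\psi$ with $\nu_i(\psi)\ge1$ on each $F_i$. It can be built face by face, starting at the vertices. Along each face, the conditions involve only normal derivatives, and these can be prescribed freely.

Extend $g$ slightly beyond $\Pi$, and let $u_i$ be the signed distance to the extension of $F_i$, negative in $\Pi$. Given $\delta>0$, choose $\tau>0$ so small that the following hold:

- $\Delta u_i+\delta\,\nabla\psi\cdot\nabla u_i\ge\delta/2$ on the layer $\{u_i\ge-\tau\}$;
- $\langle P,P\rangle\ge|\sum p_i\nabla u_i|^2\ge c\sum p_i^2$ for all $p_i\ge0$ supported in these layers.

Choose $\kappa\in(0,1/2)$ so small that
$$\int_0^\infty\frac{2\kappa\,dx}{\delta+\delta x/2+c\kappa x^2/2}<\frac\tau8 .$$
For every large $\Lambda$, there is then a smooth nondecreasing function $p$ which vanishes for $u\le-\tau$, equals $\Lambda$ for $u\ge-\tau/2$, and satisfies
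$$2\kappa p'\le\delta+\delta p/2+c\kappa p^2/2,\qquad p'\le16\Lambda/\tau .$$
Put $p_i=p(u_i)$ and $f=-\delta\psi+(1-\kappa)\sum_i\int_{-\tau}^{u_i}p$. Then
$$\begin{aligned}S-2\sum|\nabla p_i|+\langle P,P\rangle&\ge scal-C\delta+\sum\big(\delta p_i/2-2\kappa p'(u_i)+c\kappa p_i^2\big)\\&\ge scal-C'\delta+\tfrac12c\kappa\sum p_i^2 ,\end{aligned}$$
with $C'$ independent of $\delta$.

Let $X\subset\Pi$ be a smooth convex domain whose boundary lies in $\bigcup\{u_i>-\tau/4\}$. With $V=scal^-+C'\delta$ we obtain a system of dimension $n$. It is sealed for large $\Lambda$, by 2.3.

Fix $x_0\in\operatorname{int}\Pi$. For small $t$ and $\tau$, the projection of $P(x)$ to $T_{x_0}\mathbb H^n$ has positive product with the direction from $x_0$ to $x\in\partial X$. So the degree is one. Apply 2.4, and let first $\delta$ and then $t$ tend to zero. □

## 3 Hierarchies of Walls

Now let $n\in\{3,4\}$ and $M=\Gamma\backslash\mathbb H^n$. We lift $g$ to $\mathbb H^n$, where it is bi-Lipschitz to the hyperbolic metric. Curvatures, gradients and the functionals $\mathcal F_h$ refer to $g$ unless stated otherwise.

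### 3.1 Right-Angled Tilings

Let $\Pi$ be the right-angled regular dodecahedron or 120-cell, with facets numbered $1,\dots,N$. Its reflection group $W$ tiles $\mathbb H^n$ by **chambers**.

Each mirror has a **type** in $\{1,\dots,N\}$. Distinct mirrors are orthogonal or ultraparallel, and mirrors of the same type are ultraparallel. The distances between ultraparallel mirrors have a positive lower bound.

We co-orient each mirror of type $i$ toward the adjacent chambers which are separated from $\Pi$ by an even number of mirrors of type $i$. These co-orientations are invariant under the kernel $W_0$ of $W\to(\mathbb Z/2)^N$. A **marked tiling** is the image of this tiling, with its types and co-orientations, under an isometry of $\mathbb H^n$.

For a mirror $e$ with either orientation, let $d_e$ be the signed hyperbolic distance. We call $e^+=\{d_e\ge0\}$ its **outer half-space**. For oriented mirrors whose inner half-spaces meet, put
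$$A(w,e)=\begin{cases}1&\text{if }w^+\subset e^+\text{ or }e^+\subset w^+,\\0&\text{if the mirrors are orthogonal,}\\-1&\text{if }w^+\cap e^+=\emptyset.\end{cases}$$

An **$i$-cell** is the closure of a component of the complement of all mirrors of type at most $i$. The 0-cell is $\mathbb H^n$, and the $N$-cells are the chambers.

Let $C'$ be an $i$-cell in the $(i-1)$-cell $C$. Let $\mathcal E(C')$ consist of the mirrors of type $i$ which cross $C$ and bound $C'$, oriented so that $C'$ is on the inner side. Their outer half-spaces are disjoint. Define inductively $\mathcal W(\mathbb H^n)=\emptyset$ and
$$\mathcal W(C')=\mathcal E(C')\cup\{w\in\mathcal W(C):w^+\not\subset e^+\text{ for all }e\in\mathcal E(C')\}.$$
Then $C'$ is the intersection of the corresponding inner half-spaces, and no two members of $\mathcal W(C')$ are nested.

For a chamber $Q$, the set $\mathcal W(Q)$ consists exactly of its facets. Indeed, any other member $w$ would be disjoint from $Q$. At the point of $Q$ nearest to $w$, the direction toward $w$ is a nonnegative combination of orthonormal facet normals. So the normal of $w$ has positive Lorentz product with the normal of some facet. These two mirrors are not orthogonal, and hence they are nested. This is a contradiction.

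**Proposition 3.1 (Hierarchy).** *Let $\varepsilon>0$. To every $i$-cell $C$ of every marked tiling, one can assign an open set $\Omega_C\subset\mathbb H^n$, a smooth function $f$, and a locally finite family of smooth functions $p_w\ge0$, $w\in\mathcal W(C)$, with the following properties.*

**(H1)** *The function*
$$\mathcal R=scal+2\Delta f-|\nabla f|^2-2\sum_w|\nabla p_w|+\sum_{w,v}A(w,v)\,p_wp_v$$
*satisfies $\mathcal R\ge scal-i\varepsilon$ everywhere, and $\mathcal R\ge1-i\varepsilon$ outside $\Omega_C$.*

**(H2)** *For each $k\ge0$, the functions $|\nabla^kf|$ and $\sum_w|\nabla^kp_w|$ are bounded. There is a constant $L_i$ such that $p_w=0$ on $\{d_w\le-L_i\}$ and $\Omega_C\subset\{d_w<L_i\}$. These bounds are independent of the cell and of the tiling.*

**(H3)** *The sets $\Omega_C$ of distinct $i$-cells of one tiling are disjoint. The assignment is $\Gamma$-equivariant and Borel in the tiling.*

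For $i=0$, take $\Omega=\mathbb H^n$ and $f=0$. The inductive step occupies the next two sections. We fix an $(i-1)$-cell $C$ with its data. All constants will be independent of this cell and of the tiling.

### 3.2 Walls

For an oriented mirror $e$ of type $i$ crossing $C$, put
$$h_e=-\sum_{w\in\mathcal W(C)}A(w,e)\,p_w .$$
The following properties are immediate from the definition of $A$ and from (H2).

**Lemma 3.2 (Signs).** *Reversing the orientation of $e$ changes the sign of $h_e$. If $e^+\supset e_*^+$, then $h_e\le h_{e_*}$. Moreover, $h_e\le0$ on $\{d_e>L_{i-1}\}$, and $h_e\ge0$ on $\{d_e<-L_{i-1}\}$.* □

Given $L$, call $E$ a **minimizer for $e$** if
$$\{d_e<-L-1\}\subset E\subset\{d_e<L+1\}\tag{10}$$
and $E$ minimizes $\mathcal F_{h_e}$ under compactly supported changes which preserve (10).

**Lemma 3.3 (Trapping).** *If $L$ is large enough, every minimizer for $e$ has its boundary in $\{|d_e|<L\}$.*

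**Proof.** In this proof, volumes and gradients are hyperbolic. Weighted area for $g$ is comparable to hyperbolic area.

Let $\psi\ge0$ be Lipschitz, with compact support in $\{d_e>L_{i-1}\}$. Since $h_e\le0$ there, comparison with $E\setminus\{\psi>t\}$ bounds the perimeter of $E\cap\{\psi>t\}$ by a constant times the area of $E\cap\{\psi=t\}$. The linear isoperimetric inequality of $\mathbb H^n$ and the coarea formula give
$$\int_E\psi\le C_1\int_E|\nabla\psi|.\tag{11}$$

Fix a point $x_0$ of the mirror. Let $r(x)$ be the distance from $x_0$ to the foot point of $x$ on the mirror. Then $|\nabla r|\le1/\cosh d_e$. Choose $\alpha>0$ and $t_0>L_{i-1}$ with $C_1(\alpha+n/\cosh t_0)\le1/2$. Put
$$\psi=\chi(d_e)\exp(\alpha d_e-nr),$$
where $\chi$ rises linearly from $0$ to $1$ on $[t_0,t_0+1]$.

By (10), $\psi$ and $|\nabla\psi|$ are integrable on $E$, so (11) holds for this function by approximation. Absorbing the derivative of the exponential, we get
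$$\int_E\psi\le2C_1\int_{\{t_0<d_e<t_0+1\}}\exp(\alpha d_e-nr)\le C_2,$$
with $C_2$ independent of $L$.

Suppose $x$ lies in the support of $E$ and $d_e(x)>t_0+2$. Take $x_0$ to be its foot point. By (M3), $c\exp(\alpha d_e(x))\le C_2$. This bounds $d_e(x)$ independently of $L$. The same argument for the complement bounds $d_e$ from below on $\partial E$. □

Fix such an $L$. The constraints (10) are then inactive, and (M1) applies.

We make a canonical choice. Give $e$ its marked co-orientation. For a bounded open set $U$, let $E_U$ be the smallest minimizer among sets satisfying (10) which equal $\{d_e<-L-1\}$ outside $U$. By (M2), $E_U$ increases with $U$. The limit $E_e$ is a minimizer for $e$, and it is independent of the exhaustion.

Since $\mathbb H^n$ is simply connected, every component of $\partial E_e$ separates. These components are the edges of a tree, whose vertices are the components of $\mathbb H^n\setminus\partial E_e$. Consider the path in this tree from $\{d_e\le-L\}$ to $\{d_e\ge L\}$. Its first edge is the **wall** $\Sigma_e$.

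The wall is connected and unbounded, lies in $\{|d_e|<L\}$, and satisfies $H_f=h_e$. We use the same wall for both orientations of $e$, as 3.2 permits. Let $O_e$ be its closed side containing $\{d_e\ge L\}$.

**Lemma 3.4 (Separation).** *The distances between the walls of distinct mirrors of type $i$ crossing $C$ have a uniform positive lower bound. If $e^+\cap e_*^+=\emptyset$, then $O_e\cap O_{e_*}=\emptyset$.*

**Proof.** Suppose that the first assertion fails along a sequence of cells and tilings. Orient each pair so that $e^+\supset e_*^+$. Translate by $\Gamma$ and pass to a limit, using (H2) and (M1).

We obtain ultraparallel hyperplanes $e,e_*$, functions $h\le h_*$, and corresponding minimizers $E,E_*$ whose boundaries share a point $x$. The component of $\partial E$ through $x$ is noncompact. Otherwise smooth convergence would force the approximating connected walls to be compact.

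The set $E\setminus E_*$ is bounded, by (10). By (M2), $E\cap E_*$ and $E\cup E_*$ are minimizers for $e$ and $e_*$, respectively. Hence their boundaries are smooth, and $\partial E$ and $\partial E_*$ are tangent at every common point.

If the normals agree at such a point, the strong maximum principle shows that the boundaries coincide nearby: compare $E\cap E_*$ first with $E$ and then with $E_*$. If the normals are opposite, the density estimates show that $E\cap E_*$ is locally empty and $E\cup E_*$ is locally everything. Again the boundaries coincide nearby.

Thus $\partial E$ and $\partial E_*$ share a noncompact component. It lies within distance $L$ of two ultraparallel hyperplanes, which is impossible.

For the second assertion, $\Sigma_{e_*}$ has points with $d_e<-L$. It is connected and disjoint from $\Sigma_e$, so it misses $O_e$. Likewise, $\Sigma_e$ misses $O_{e_*}$. The connected set $O_e$ therefore lies on the inner side of $\Sigma_{e_*}$. □

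### 3.3 Layers

**Proof of 3.1.** Let $C'\subset C$ be an $i$-cell. Put
$$\Omega_{C'}=\Omega_C\setminus\bigcup_{e\in\mathcal E(C')}O_e .$$
Two distinct $i$-cells in $C$ have bounding mirrors of type $i$ whose inner half-spaces are disjoint or complementary. By 3.4, their sets $\Omega$ are disjoint.

**Step 1: Adding a layer.** Let $u$ be the signed $g$-distance to $\Sigma_e$, positive in $O_e$. By (M1) and 3.4, there is a uniform $r>0$ such that the tubes $\{|u|\le r\}$ are embedded and pairwise disjoint. There is also a uniform $C_0$ with
$$|h_e|\le C_0\quad\text{everywhere},\qquad|\Delta_fu-h_e|\le C_0|u|\quad\text{on the tube}.$$

Take $\delta>0$ small, put $\tau=\delta/2C_0\le r/2$, and then take $\Lambda$ large. Choose smooth functions $p$ and $z$ of $u$ as follows.

- $p$ is nondecreasing, equals $0$ for $u\le-\tau$, and equals $\Lambda$ for $u\ge0$.
- On $[-r,0]$, we have $0\le z\le\delta$ and $|z'|\le4\delta/r$. Also $z=0$ near $-r$, and $z=\delta$ on $[-\tau,0]$.
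- On $[0,r]$, we have $\max(\delta,8C_0u)\le z\le\Lambda$ and $|z'|\le\Lambda z/8$. Also $z=\Lambda$ near $r$.

The last condition can be met for large $\Lambda$, by letting $z$ grow exponentially.

Put $b=p-z$, which vanishes near $u=\pm r$. Add $\int_{-r}^ub$ to $f$, and introduce $p_e=p(u)$. Extend both functions by constants on the two sides of the tube.

The new cross terms in $\mathcal R$ add up to $-2p_eh_e$. Within the tube, $\mathcal R$ therefore changes by
$$2b'-b^2+2b\,\Delta_fu-2p'+p^2-2p\,h_e\ \ge\ -2z'+z(2p-z)-2C_0\big(z+|b||u|\big).$$
We estimate the right side on three intervals.

- On $[-r,-\tau]$ it is at least $-C_3\delta$, for a uniform $C_3$.
- On $[-\tau,0]$ it is at least $\delta p-C_3\delta$.
- On $[0,r]$ it is at least $\Lambda z/4\ge\Lambda\delta/4$, provided $\Lambda\ge8C_0$.

In the rest of $O_e$, the change is at least $\Lambda^2-2C_0\Lambda$.

Choose $\delta$ with $C_3\delta\le\varepsilon$. Then choose $\Lambda$ so large that the new $\mathcal R$ is at least $1$ on $O_e$. By 3.4, the modifications for different $e\in\mathcal E(C')$ have disjoint supports. Performing all of them gives (H1), for the index set $\mathcal W(C)\cup\mathcal E(C')$.

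**Step 2: Merging.** If $w\in\mathcal W(C)$ satisfies $w^+\subset e^+$ for some $e\in\mathcal E(C')$, put $\bar w=e$. This $e$ is unique. For all other indices, put $\bar w=w$. For $v\in\mathcal W(C')$, replace $p_v$ by $\sum_{\bar w=v}p_w$.

This does not increase $\sum|\nabla p_w|$. It does not decrease the quadratic term either, because
$$A(w,v)\le A(\bar w,\bar v).$$
Indeed, there is nothing to prove if the right side is $1$. If it is $-1$, then $w^+\subset\bar w^+$ and $v^+\subset\bar v^+$ are disjoint. If it is $0$, then $w$ and $v$ are not nested, since every nested pair has $\bar w=\bar v$.

Thus (H1) persists. Property (H2) follows from (M1) and 3.3.

The constants and the functions $p,z$ are the same for all cells and tilings at this stage. The remaining operations are canonical: smallest minimizers, monotone limits, the selection of a component, and distance functions. They commute with $\Gamma$. They are also Borel, since smallest minimizers depend lower semicontinuously on their data. This proves (H3). □

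### 3.4 Chambers and Averages

**Proposition 3.5 (Chamber Inequality).** *For small $\varepsilon$, every chamber $Q$ of every marked tiling satisfies*
$$\int_{\Omega_Q}\big(scal^-+(N+1)\varepsilon\big)^{n/2}\,dV_g\ \ge\ \big(n(n-1)\big)^{n/2}\,vol(\Pi).$$

**Proof.** Let $a_i$ be the outer unit normals of $Q$, let $d_i$ be the signed hyperbolic distances to its mirrors, and let $f,p_i$ be the data from 3.1. We make these into an essential system with $K=Q$.

**Step 1: Removing overlaps.** Let $i,k$ be nonadjacent facets. Replace $(p_i,p_k)$ by
$$\big(\theta(p_i-p_k),\ \theta(p_k-p_i)\big).$$
Here $\theta$ is a smooth uniform approximation of $t\mapsto\max(t,0)$, with $\theta=0$ for $t\le0$ and $0\le\theta'\le1$.

This does not increase either function, or the sum of their gradient norms. It changes the term $(p_i-p_k)^2$ in $\mathcal R$ arbitrarily little. All other cross terms have nonpositive coefficients, so they do not decrease.

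Do this successively for all nonadjacent pairs, losing at most $\varepsilon$ in (H1). Afterwards $p_ip_k=0$ for every such pair. Since adjacent facets are orthogonal,
$$\sum A(i,k)\,p_ip_k=\sum p_i^2=\langle P,P\rangle.\tag{12}$$

**Step 2: Sealing.** Add $q(d_i)$ to each $p_i$. Here $q$ is smooth and nondecreasing, vanishes on $(-\infty,L_N]$, and is eventually linear with positive slope. Choose the slope so small that $2\sum|\nabla q(d_i)|\le1/4$.

By (H2), the added functions vanish on $\Omega_Q$, and the products for nonadjacent facets remain zero. So (12) persists, and $\mathcal R$ stays positive outside $\Omega_Q$. Put $V=\mathcal R^-$. Then
$$V\le\big(scal^-+(N+1)\varepsilon\big)\,\mathbf 1_{\Omega_Q}.$$

Let $X$ be the hyperbolic ball of radius $\Lambda$ about a point $x_0\in\operatorname{int}Q$. These data form a system of dimension $n$, with excess $\mathcal R+V$.

Since $Q$ is compact, $\max_id_i\ge\Lambda-C$ near $\partial X$. Thus $\sum p_i^2$ is comparable to $\Lambda^2$ there. The gradients of the $p_i$, and the first two derivatives of $f$, are bounded independently of $\Lambda$. By 2.3, the system is sealed for large $\Lambda$.

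**Step 3: The degree.** For nonadjacent $i,k$, the set $\{d_i\ge-L_N\}\cap\{d_k\ge-L_N\}$ is bounded. For large $\Lambda$, the linear homotopy from $P$ to
$$P_1=\sum\max(d_i,0)\,a_i$$
therefore stays spacelike on $\partial X$.

At $x=x_0\cosh\Lambda+\omega\sinh\Lambda$, we have $\langle P_1,x\rangle>0>\langle P_1,x_0\rangle$. Hence $\langle P_1,\omega\rangle>0$, and the degree is one. Proposition 2.4 now gives the assertion. □

**Proof of Theorem 1.** Let $G$ be the isometry group of $\mathbb H^n$. Normalize its Haar measure to project to hyperbolic volume. Since $G$ is unimodular,
$$|\Gamma\backslash G|=vol(M,g_0),\qquad|G/W_0|=2^Nvol(\Pi).$$

For $\beta\in G$ and a chamber $Q$ of the standard tiling, let $\Omega(\beta,Q)$ be the set assigned to $\beta Q$ in the marked tiling moved by $\beta$. By (H3), these sets are disjoint for fixed $\beta$, and
$$\Omega(\alpha\beta w,Q)=\alpha\,\Omega(\beta,wQ)\qquad(\alpha\in\Gamma,\ w\in W_0).$$

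Let $T$ consist of $2^N$ chambers representing the $W_0$-orbits. Put $d\mu=(scal^-+(N+1)\varepsilon)^{n/2}dV_g$. Unfolding first $\Gamma$ and then $W_0$ gives
$$\sum_{Q\in T}\int_{\Gamma\backslash G}\mu\big(\Omega(\beta,Q)\big)\,d\beta=\int_M\int_{G/W_0}\sum_{\text{all }Q}\mathbf 1_{\Omega(\beta,Q)}(x)\,d\beta\,d\mu(x)\le2^Nvol(\Pi)\,\mu(M).$$
By 3.5, the left side is at least
$$2^N\,vol(M,g_0)\,\big(n(n-1)\big)^{n/2}\,vol(\Pi).$$
Cancel $2^Nvol(\Pi)$ and let $\varepsilon\to0$. □

**Proof of Theorem 2.** Apply Theorem 1 to a Yamabe metric in each conformal class. This shows that every Yamabe constant $Y([g])$ is at most
$$Y([g_0])=-n(n-1)\,vol(M,g_0)^{2/n}.$$
So $\sigma(M)=Y([g_0])$. For $n=4$, the Chern–Gauss–Bonnet formula gives $vol(M,g_0)=\frac{4\pi^2}3\chi(M)$.

Hölder's inequality, applied to a minimizer of the Yamabe quotient, gives
$$Y([g])\ge-\|scal_g^-\|_{L^{n/2}}.$$
Equality forces this minimizer to be constant. So equality in Theorem 1 means that $g$ is a Yamabe metric realizing $\sigma(M)<0$. Such a metric is Einstein [S].

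Rescale it so that $Ric_g=-(n-1)g$. Then $vol(M,g)=vol(M,g_0)$. By [BCG2], a metric on $M$ with $Ric_g\ge-(n-1)g$ and this volume is isometric to $g_0$. □
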